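# The minimalist conjecture for quadratic twists in characteristic two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be a non-isotrivial elliptic curve over a global field of characteristic 2. We prove that 100% of its quadratic twists have $2^\infty$-Selmer corank at most 1. Consequently 100% have rank at most 1, and 100% of those with root number $+1$ have nonzero central $L$-value. The constant field is fixed and arbitrary.

## 1. Introduction

Let $K$ be the function field of a smooth projective geometrically connected curve $X/\mathbb F_q$, with $q$ even. Put $\wp h=h^2+h$, and $|z|=q^{\deg z}$ for a place $z$. A quadratic character is an element $\chi\in H^1(K,\mathbb F_2)=K/\wp K$. Its conductor has the form $2D_\chi$. *Density* means limiting proportion among the characters with $\deg D_\chi=n$, as $n\to\infty$.

For an elliptic curve $E/K$, let $r(\chi)$ be the $\mathbb Z_2$-corank of the flat Selmer group $\mathrm{Sel}_{2^\infty}(E^\chi/K)$. The minimalist conjecture, which goes back to Goldfeld [G], predicts that almost all twists have the least rank allowed by their root number. We prove its Selmer form (compare [EL, §1]) in characteristic 2.

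**Theorem 1.** *If $E/K$ is non-isotrivial, the characters with $r(\chi)\ge2$ have density zero.*

**Corollary 2.** *Let $E/K$ be non-isotrivial.*

1. *For 100% of $\chi$, the group $E^\chi(K)$ has rank at most 1.*
2. *Both root numbers occur with positive density. For 100% of the twists of root number $+1$, we have $L(E^\chi,1)\neq0$ and the Birch–Swinnerton-Dyer conjecture holds. For 100% of the others, $r(\chi)=1$.*
3. *If $E$ has a multiplicative place, then among characters unramified at the bad places, $r=0$ and $r=1$ each have density $1/2$.*
4. *If $E$ is semistable, analytic rank zero has density $\frac12+\frac12\prod_{z\ \mathrm{bad}}(|z|+1)^{-1}$ among all twists.*

We do not prove that the twists with $r(\chi)=1$ have analytic rank one. That would follow from finiteness of their Tate–Shafarevich groups.

**Previous results.** Smith proved the Selmer form of the conjecture over $\mathbb Q$ [S1, S2]. The analytic form over $\mathbb Q$ has since been announced in [O]; see also [BT].

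In odd characteristic, Comeau-Lapointe [CL] obtained at least 12.5% of twists of rank zero and 37.5% of rank one over $\mathbb F_q(t)$. Ellenberg and Landesman [EL] proved the Selmer form, under hypotheses on the curve, up to an error that vanishes only as $q\to\infty$. For moments and distributions of finite Selmer groups, see [LL, P]. Koymans, Pagano and Shusterman [KPS] proved 100% central nonvanishing for imaginary quadratic Dirichlet characters when $q\equiv1\pmod 8$.

All these works exclude characteristic 2. There Achenjang [A] bounded the average size of the 2-Selmer group in the family of all elliptic curves. To my knowledge, Theorem 1 is the first density-one result of this kind for non-isotrivial curves over a fixed function field of any characteristic.

**Method.** Cais, Ellenberg and Zureick-Brown [CEZ] model $p$-power torsion in characteristic $p$ by treating the semilinear algebra of Frobenius and the Cartier operator as random. Like them, we work in the defining characteristic, here with Selmer groups, and we prove the randomness needed.

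On a suitable vector space of twists, all the Selmer groups come from one matrix over a group ring. Its $k$-th binary digit has degree $k$ in the twisting parameter. Its $k$-th derivative is computed modulo 2 by Frobenius and the Cartier operator, and equals the value of an algebraic differential at a ramified place. Monodromy shows that this differential is nonzero.

Comparing cubes of twists is Smith's idea [S1], and repeated Cauchy–Schwarz is used for this purpose in [KPS]. We also draw on Selmer complexes [N], Mazur and Rubin's organizing matrices, and the $p$-descents of Kramer, Voloch and Ulmer. Formula (6) below is a version of the Mazur–Tate height.

Besides class field theory, Riemann–Roch and Weil's bounds, we use three results.

- **Local flat duality** [M, III.6–7]. Cup product is a perfect pairing for Cartier dual finite group schemes, and the Kummer image of an elliptic curve is its own annihilator.
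- **Parity** [TY]. The root number of $E^\chi$ is $(-1)^{r(\chi)}$.
- **Kato–Trihan** [KT]. If the 2-part of the Tate–Shafarevich group is finite, the Birch–Swinnerton-Dyer conjecture holds.

## 2. Boxes of characters

For a finite set $J$ of places, write $K_J=\prod_{z\in J}K_z$, write $\Omega_J$ for its differentials, and put
$$\int_J\theta=\sum_{z\in J}\mathrm{Tr}_{k(z)/\mathbb F_2}\mathrm{Res}_z\theta .$$
The Cartier operator $C$ satisfies $\int\wp(h)\theta=\int h(1+C)\theta$. The group $H^1(K_z,\mu_2)$ consists of the $C$-fixed, or *logarithmic*, forms $du/u$. By Schmid's formula, such a form pairs with $f\in K_z/\wp K_z$ to give $\int_zf\,du/u$.

The curve $E$ has an equation $y^2+xy=x^3+ax^2+1/j$, where only $a$ modulo $\wp K$ matters. So $E$ is a Frobenius twist if $j\in K^2$. By isogeny invariance we may assume $j\notin K^2$. Let $E_i$ be the $i$-th Frobenius twist of $E$.

Fix a finite set $S_0$ containing all bad and supersingular places, with $\mathrm{Pic}(X\setminus S_0)=0$, and a place $\infty\in S_0$. On $X\setminus S_0$, the group $E_i[2]$ is an extension of $\mathbb F_2$ by $\mu_2$. Its class is the logarithmic form $\kappa_i$, where $\kappa_0=dj/j\ne0$ and $\kappa_i=0$ for $i\ge1$.

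For $\pi\neq\infty$, Serre duality gives:

**(SD)** If a form $\xi$ is regular at $\pi$ and $\int_\pi f\xi=0$ for all $f\in H^0(\mathcal O(\pi-\infty))$, then $\xi$ is congruent modulo $\pi$ to an element of $H^0(\Omega(\infty))$.

### Counting

A *formal character* is an element of
$$\bigoplus_{z\in S_0}H^1(K_z,\mathbb F_2)\ \oplus\bigoplus_{z\notin S_0}H^1(K_z,\mathbb F_2)/H^1_{\rm ur}.$$
By class field theory, the characters are the formal characters that kill the finite group $\mathcal O_{S_0}^\times/2$.

At $z\notin S_0$ there are $|z|^d-|z|^{d-1}$ components of conductor exponent $2d>0$. For $d=1$ they are the nonzero simple polar parts. The generating series by $\deg D$ is therefore $2^{|S_0|}Z_X(qu)/Z_X(u)$. Its only pole in $|u|\le q^{-3/2}$ is simple, at $q^{-2}$. For a random formal character with $\deg D=n$, the Euler product gives:

- $\Pr(D\ge D')\ll q^{-\deg D'}$ for every effective $D'$.
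- For places of degree at most $n/10$, the events $z\le D$ have probability $(|z|+1)^{-1}$ and are pairwise independent, up to errors $O(q^{-n/2})$.
- The components at $S_0$ are asymptotically independent, with weights proportional to $|z|^{-\mathrm{cond}(\chi_z)}$.

Put $d_0=(\log n)^3$. Let $\Pi$ be the set of places of $D$ of degree greater than $d_0$, and let $S$ consist of $S_0$ and the other places of $D$. Put $N=|\Pi|$, $\Sigma=S\cup\Pi$ and $U=X\setminus\Sigma$. By the Markov and Chebyshev inequalities, with probability $1-o(1)$:

**(G1)** $\frac12\log n\le N\le2\log n$ and $|S|\le(\log\log n)^2$. All places of $\Pi$ are simple in $D$, and at least one has odd degree.

For large $n$, none of the nonzero forms $du/u$ with $u\in\mathcal O_{S_0}^\times$ vanishes on $\Pi$. So on varying one polar part in $\Pi$, a proportion $|\mathcal O_{S_0}^\times/2|^{-1}+o(1)$ of the formal characters are characters. Thus density-one statements and the limiting law at $S_0$ both pass to characters.

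It now suffices to prove Theorem 1 with the components at $S_0$ fixed. We later choose an integer $m$ and finite groups $B_z\subset H^1(K_z,\mathbb F_2)$ for $z\in S_0$, all independent of $n$. Implied constants may depend on these data. For $z\in S\setminus S_0$, let $B_z$ be generated by $\chi_z$ and the unramified class.

The following also hold with probability $1-o(1)$.

**(G2)** No $\pi\in\Pi$ is a zero of a nonzero form whose poles are simple and lie in $\Sigma\setminus\{\pi\}$, and whose residues away from $\infty$ lie in $\mathbb F_2$.

**(G3)** No nonzero class in $H^1(U,\mathbb F_2)$ lies in $B_z$ for all $z\in S$ and is trivial at all places of $\Pi$.

**(G4)** The bit $t_\pi=\int_\pi\chi\,\kappa_0$ equals 1 for at least $N/3$ places $\pi\in\Pi$.

To see this, condition a formal character on its part outside $\Pi$ and on the degrees in $\Pi$. The places of $\Pi$ are then uniform among distinct places of those degrees, and their polar parts are independent and uniform.

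For (G2), there are $n^{O(1)}$ forms, each with $O(n)$ zeros. For (G3), there are $2^{O(|S|)}$ candidates. By Weil's bound, a nonconstant candidate splits throughout $\Pi$ with probability at most $(2/3)^N$. The constant candidate is excluded by (G1). For (G4), each $t_\pi$ is a nonzero linear function of the polar part at $\pi$.

### Boxes

Define
$$V_\pi=\{f\in H^0(\mathcal O(\pi-\infty)):f\in\wp\mathcal O_z\text{ for all }z\in S\},\qquad V=\bigoplus_{\pi\in\Pi}V_\pi .$$
Then $V$ embeds in $K/\wp K$, and $|V_\pi|\ge q^{d_0}2^{-O(|S|)}$.

Let $\mathcal X=H^1(U,\mu_2)$ be the space of logarithmic forms on $U$. The residue map $\mathrm{res}:\mathcal X\to\mathbb F_2^\Pi$ is onto, with kernel of dimension $|S|-1$. For $f=\sum f_\pi\in V$, $x\in\mathcal X$ and $Y\in\mathbb F_2^\Pi$, the residue theorem gives
$$\int_\Pi Yfx=\sum_{\pi\ne\pi'}(Y_\pi+Y_{\pi'})\,\mathrm{res}_{\pi'}(x)\,\mathrm{Tr}f_\pi(\pi')=:R_f(Y,\mathrm{res}\,x).\tag1$$

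*For uniform $f\in V$, the form $R_f$ is uniform among bilinear forms on $(\mathbb F_2^\Pi/\mathbf 1)\times\mathbb F_2^\Pi$.* Indeed, by (SD), a relation among the functionals $\mathrm{Tr}f(z)$ on $H^0(\mathcal O(\pi-\infty))$, for $z\in\Sigma\setminus\{\pi,\infty\}$, would produce a form forbidden by (G2). So the $N(N-1)$ bits $\mathrm{Tr}f_\pi(\pi')$ are independent and uniform.

We call $\chi+V$ a *box*. All but a fraction $o(1)$ of its members have the same conductor as $\chi$. These members share $S$, $\Pi$, $V$, the components at $S$ and, by (1), the bits $t_\pi$. It therefore suffices to work uniformly in each box satisfying (G1)–(G4) and one more condition, (G5), introduced in §6.

## 3. Cohomology modulo 2

Let $\mathcal G=E_i[2]$ and $\kappa=\kappa_i$. By the Artin–Schreier and Cartier sequences, the flat cohomology of $\mathcal G$ is computed by the étale complex
$$\mathcal O\longrightarrow\mathcal O\oplus\Omega\longrightarrow\Omega,\qquad h\mapsto(\wp h,h^2\kappa),\quad(g,\omega)\mapsto g\kappa+(1+C)\omega.\tag2$$

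Take the fibre of $R\Gamma(U,\mathcal G)\to R\Gamma(K_\Pi,\mathbb F_2)$. It has no $H^0$, and its $H^1$ is
$$\mathcal H=\frac{\{(g,\omega,Y)\in\mathcal O(U)\times\Omega(U)\times K_\Pi:\ (1+C)\omega=g\kappa,\ \wp Y=g\}}{\{(\wp h,h^2\kappa,h):h\in\mathcal O(U)\}}.$$
Let $\mathcal Y$ be the analogous group of pairs $(g,Y)$. It contains $\mathbb F_2^\Pi/\mathbf 1$ as the classes with $g=0$. If $\kappa=0$, then $\mathcal H=\mathcal X\oplus\mathcal Y$.

A class $v=(g,\omega,Y)$ has three additive invariants:

- $x(v)=\omega+Y_0^2\kappa\in\Omega_{K^s}/\mathbb F_2\kappa$, where $Y_0\in K^s$ is any root of $\wp Y_0=g$. This is the restriction of $v$ to $H^1(K^s,\mathcal G)$.
- $y(v)=(g,Y)\in\mathcal Y$.
- $\mathrm{res}(v)\in\mathbb F_2^\Pi$, the vector of residues of the logarithmic forms $\omega+Y_\pi^2\kappa$.

Now take the further fibre of the map to $R\Gamma(K_S,\mathcal G)$, and write $H_c^*$ for its cohomology. Its 2-cocycles are the quadruples
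$$(\alpha,a,b,\beta)\in\Omega(U)\times K_\Pi\times K_S\times\Omega_S\quad\text{with}\quad\alpha+b\kappa+(1+C)\beta=0\text{ in }\Omega_S.$$
Its 2-coboundaries are
$$(g\kappa+(1+C)\omega,\ g+\wp Y,\ g+\wp h,\ \omega+h^2\kappa),$$
with $g,\omega$ global, $Y\in K_\Pi$ and $h\in K_S$. The map to $\Omega_S$ defining the cocycles is open and onto, since $1+C$ is open and $\Omega(U)$ is dense. Hence $H^3_c=0$.

**Lemma 3.** *For $w=(g',\omega',Y')$, the formula*
$$\langle(\alpha,a,b,\beta),w\rangle=\int_\Pi\big(Y'\alpha+a(\omega'+Y'^2\kappa)\big)+\int_S\big(g'\beta+b(\omega'+g'\kappa)\big)\tag3$$
*identifies $\mathcal H$ with the continuous dual of $H^2_c$. The term at $z\in S$ is the local duality pairing.*

*Proof.* The groups $\mathcal O(U)$ and $\Omega(U)$ are exact annihilators of each other under $\int_\Sigma$. Using the cocycle relation, every continuous character of the cocycles can therefore be written
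$$\int_\Pi(Y'\alpha+a\theta_\Pi)+\int_S(g'\beta+b\theta_S).$$
It kills the coboundaries of all $\omega$ exactly when $(\wp Y',g')$ is a global function, again called $g'$. It kills those of all $g$ exactly when $(\theta_\Pi+Y'\kappa,\theta_S)$ is a global form, which we write as $\omega'+g'\kappa$. It then kills those of $Y$ and $h$ exactly when $(1+C)\omega'=g'\kappa$. This gives (3).

The character is trivial exactly when, on all quadruples, it equals $\int_Sh(\alpha+b\kappa+(1+C)\beta)$ for some $h\in K_S$. This means that $h$ is global and $w=(\wp h,h^2\kappa,h)$.

The last assertion is Schmid's formula when either class comes from $\mu_2$. If $\kappa=0$, both pairings vanish on the étale summand. If $\kappa\ne0$, then $H^2(K_z,\mathcal G)=0$, so corestriction from a separable quadratic extension is onto on $H^1$. The projection formula then reduces us to the first case. ∎

Let $\mathcal H_B\subset\mathcal H$ consist of the classes with $[g]\in B_z$ for all $z\in S$. It has dimension $O(\log n)$. By (G3), its elements have the form $(0,x,Y)$ with $x\in\mathcal X$ and $Y\in\mathbb F_2^\Pi$.

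The definitions and Lemma 3 apply equally over a field $K\subset L\subset K(\wp^{-1}V)$, using the places above $S$ and $\Pi$. Note that $S$ splits completely in $L$. Since $H^0=0$, the Galois invariants of $\mathcal H_B(L)$ are $\mathcal H_B(K)$. The Galois group is a 2-group, so
$$\dim\mathcal H_B(L)\ll[L:K]\log n.\tag4$$
This bound does not use (G3).

## 4. The Selmer matrix

Put $A_i=E_i^\chi$, with Frobenius and Verschiebung isogenies $\mathrm{Fr}$ and $\mathrm{Ver}$. Let $T^+/2^l$ and $T^-/2^l$ be the multiplicative and étale parts of $A_0[2^l]$. They are Cartier dual. Cohomology of $T^\pm$ means the inverse limit over $l$.

**Lemma 4.** *There are closed saturated submodules $\mathcal L_z^+\subset H^1(K_z,T^+)$ for $z\in S$, and a constant $c$ depending only on the data at $S_0$, such that:*

1. *The annihilator $B_z^+\subset H^1(K_z,\mathbb F_2)$ of $\mathcal L_z^+/2$ is finite. It lies in $B_z$ for $z\notin S_0$, and $\sum_z\dim B_z^+\ge|S|$.*
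2. *If a class in $H^1(K_z,T^+/2^{l+c})$ becomes a Kummer class of $A_0$, then its reduction modulo $2^l$ lies in $\mathcal L_z^+/2^l$.*

*Proof.* The module $H^1(K_z,T^+)$ is torsion-free, and there is an exact sequence
$$0\to H^1(K_z,T^+)/2^l\to H^1(K_z,T^+/2^l)\to H^2(K_z,T^+)[2^l]\to0.$$
Here $H^2(K_z,T^+)$ is procyclic, dual to the invariants of $T^-\otimes\mathbb Q_2/\mathbb Z_2$. If $2^{c_1}$ kills its torsion, any class modulo $2^{l+c_1}$ reduces into $H^1(K_z,T^+)/2^l$.

Choose a zero $z_0\in S_0$ of $j$. For $z\neq z_0$, take $\mathcal L_z^+=H^1(K_z,T^+)$. If $z\notin S_0$, inertia acts on $T^-$ with image $\{\pm1\}$. So $H^2$ has order 2, and $B_z^+$ is generated by the character of $T^-/4$. That character is $\chi_z$ plus an unramified character.

At $z_0$, the kernel of $A_0(K_{z_0})\to H^1(K_{z_0},T^-)$ is $\bigcap_l\mathrm{Ver}^lA_l(K_{z_0})$. This is finite: over a finite extension the curves have good supersingular reduction, and $\mathrm{Ver}$ strictly raises valuations on their formal groups. Since $A_0(K_{z_0})$ has infinite $\mathbb Z_2$-rank, we can choose $|S_0|$ points with independent images.

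By duality, pairing with these images gives a map $\phi:H^1(K_{z_0},T^+)\to\mathbb Z_2^{|S_0|}$ whose cokernel is killed by some $2^{c_2}$. Take $\mathcal L_{z_0}^+=\ker\phi$. Then $\dim B_{z_0}^+\ge|S_0|$, which proves (1). Kummer classes are mutually orthogonal, so (2) holds with $c=c_1+c_2$. ∎

Fix integers $I$ and $m\ge4$. We treat two kinds of data in parallel.

- **Case $A_i$** ($0\le i<I$): $\mathcal T=A_i[2^m]$ and $\mathcal L_z=A_i(K_z)$, with the Kummer map.
- **Case $+$**: $\mathcal T=T^+/2^m$ and $\mathcal L_z=\mathcal L_z^+$. Modulo 2, we regard this as the multiplicative summand of §3 with $\kappa=0$.

For $z\in S_0$, choose $B_z$ to contain $B_z^+$ and the étale parts of the mod 2 Kummer classes of all these $A_i$. The latter form the groups $A_i(K_z)/\mathrm{Ver}A_{i+1}(K_z)$, which are finite because $\mathrm{Ver}$ is étale. For $z\in S\setminus S_0$ the same containments already hold, because the curves have good ordinary reduction over $K_z(\chi)$.

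Let $G=\mathrm{Gal}(K(\wp^{-1}V)/K)$ and $\Lambda=(\mathbb Z/2^m)[G]$. For a finite $\Lambda$-module $P$, define $\mathcal C(P)$ as the fibre of
$$R\Gamma(U,\mathcal T\otimes P)\oplus\bigoplus_{z\in S}(\mathcal L_z\otimes^{\mathbf L}_{\mathbb Z}P)[-1]\longrightarrow R\Gamma(K_S,\mathcal T\otimes P)\oplus R\Gamma(K_\Pi,\mathcal T^{\rm et}\otimes P).$$
This makes sense because the decomposition groups at $S$ act trivially on $P$. The projection formula gives $\mathcal C(P)=\mathcal C(\Lambda)\otimes^{\mathbf L}_\Lambda P$. Put
$$W=H^1\mathcal C(\mathbb F_2),\qquad W^*=H^2\mathcal C(\mathbb F_2)^\vee.$$

**Lemma 5.** *The complex $\mathcal C(\Lambda)$ is represented by a matrix $M:\Lambda^s\to\Lambda^{s^*}$ in degrees 1 and 2, with entries in the maximal ideal, and $s\le s^*=O(\log n)$.*

*Both $W$ and $W^*$ lie in $\mathcal H_B$, and likewise over each $L$. In Case $A_i$, $W=W^*$. In Case $+$, $W\subset\mathcal X$ and $W^*\subset\mathcal Y$. In both cases $W^*$ contains every $(0,0,Y)$, and $W$ contains a subspace $\mathcal X'\subset\mathcal X$ of codimension $O(|S|)$.*

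*Proof.* For $P=\mathbb F_2$, the local condition at $z$ is an isomorphism on $H^0$. On $H^1$ it is the inclusion of the open subgroup $\mathcal L_z/2$, and it has no $H^2$. So $\mathcal C(\mathbb F_2)$ has cohomology only in degrees 1 and 2.

The group $W$ is cut out by the conditions $\mathcal L_z/2$. By Lemma 3, $W^*$ is cut out by their annihilators. This gives the stated descriptions, with $\mathcal X'$ the forms orthogonal to all $B_z$. In particular the cohomology is finite, and a minimal free resolution gives $M$.

In Case $A_i$ we have $s=s^*$. In Case $+$, both $H^1(U,\mu_2)$ and $H^2(U,\mu_2)$ have dimension $|\Sigma|-1$. Hence $s^*-s=\sum_z(\dim B_z^+-1)\ge0$. ∎

### Digits and derivatives

For $\Phi=\sum\Phi_\sigma\sigma\in\Lambda$ and $f\in V$, put $\Phi(f)=\sum\Phi_\sigma(-1)^{f(\sigma)}$. Then $M(f)$ represents the complex for $\chi+f$.

For $k\le m$, let $W_k\subset W$ and $W_k^*\subset W^*$ be the mod 2 reductions of the vectors $a$ and $b$ satisfying $M(f)a\equiv0$ and $bM(f)\equiv0$ modulo $2^k$. For $k<m$, define
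$$\beta_k(\bar a,\bar b)=bM(f)a/2^k\bmod2.$$
Smith normal form shows that $|W_k^*|\ge|W_k|$ and that $W_{k+1}=\{v\in W_k:\beta_k(v,W_k^*)=0\}$.

Write $\partial_h\Phi(f)=\Phi(f+h)-\Phi(f)$. Checking on group elements gives, for $k<m$,
$$\partial_{f_1}\cdots\partial_{f_k}\Phi\equiv2^k\Phi^{[k]}(f_1,\dots,f_k)\pmod{2^{k+1}},\qquad\Phi^{[k]}=\sum_\sigma\Phi_\sigma\prod_jf_j(\sigma)\in\mathbb F_2.\tag5$$
The form $\Phi^{[k]}$ is multilinear. It is the coefficient of $\epsilon_1\cdots\epsilon_k$ in the image of $\Phi\bmod2$ under $\sigma\mapsto\prod(1+\epsilon_jf_j(\sigma))$, where $\epsilon_j^2=0$.

For $f\in V$, let $\delta_f$ be the connecting map of $0\to\mathbb F_2\epsilon\to\mathbb F_2[\epsilon]\to\mathbb F_2\to0$, with Galois action $1+\epsilon f$.

**Lemma 6.** *Over any $L$ as above, let $v=(g,\omega,Y)\in W(L)$ and $w=(g',\omega',Y')\in W^*(L)$. For any $Z\in K_S$ with $\wp Z=f$,*
$$\langle\delta_fv,w\rangle=\int_\Pi f\eta+\int_SZ^2(g'\omega+g\omega'+gg'\kappa),\tag6$$
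*where $\eta=Y'(\omega+Y^2\kappa)+Y(\omega'+Y'^2\kappa)+YY'\kappa$.*

*Proof.* Put $u=1+\epsilon f$, and let Frobenius and $C$ act $\epsilon$-linearly. The twist of (2) has differentials
$$h\mapsto(h^{(2)}+uh,\ h^{(2)}\kappa),\qquad(g,\omega)\mapsto u(g\kappa+\omega)+C\omega.$$
Indeed, on the cover $\wp Z=f$, multiplication by $1+\epsilon Z$, $1+\epsilon Z^2$, $1+\epsilon Z$ in degrees $0,1,2$ identifies the untwisted complex with this one. Replacing $Z$ by $Z+1$ multiplies this identification by $1+\epsilon$.

Lift $(g,\omega,Y)$ with zero $\epsilon$-part, and lift its local conditions through this identification. The coboundary is $\epsilon$ times
$$(f(g\kappa+\omega),\ fY,\ Z^2g,\ Z^2\omega).$$
Apply (3), using $g=Y^2+Y$ at $\Pi$. ∎

## 5. The first digit

Call $f\in V$ *good* for the case under consideration if:

- **(a)** for all $v\in W_2$ and $w\in W_2^*$, the vectors $\mathrm{res}(v)$ and $\mathrm{res}(w)$ have at least three common zeros;
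- **(b)** the map $(x,y)$ is injective on $W_2^*$, and in Case $A_0$ the map $x$ is injective on $W_2$.

Goodness depends only on $M(f)\bmod4$.

**Lemma 7.** *A fraction $1-o(1)$ of the $f\in V$ are good.*

*Proof.* Equations (1), (5) and (6) give
$$\beta_1^f(v,w)=\beta_1^0(v,w)+R_f(y(w),\mathrm{res}\,v)+R_f(y(v),\mathrm{res}\,w).$$

Fix $v,w$. Let $a$ and $b$ be the dimensions of $\langle\mathrm{res}\,v,\mathrm{res}\,w\rangle$ and $\langle y(v),y(w)\rangle$. By Lemma 5, the conditions $v\in W_2$ and $w\in W_2^*$ prescribe $R_f(\cdot,\rho)$ for $\rho$ in the first span. They also prescribe $R_f(y,\cdot)$ on $\mathrm{res}\,\mathcal X'$ for $y$ in the second span. Their probability is therefore at most $2^{-(a+b)N+O(|S|)}$.

Suppose $(v,w)$ violates (a). Then $a\ge1$. There are $O(N^2)$ choices for the residue vectors if $a=1$, and $O(N^23^N)$ if $a=2$. Each extends to at most $2^{bN+O(|S|)}$ pairs. So (a) fails with probability $O(N^2(3/4)^N2^{O(|S|)})=o(1)$.

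Condition (b) is automatic if $\kappa=0$. In Case $A_0$, the kernel of $x$ consists of the classes $(0,0,Y)$, and that of $(x,y)$ is generated by $(0,0,\mathbf1)$.

The class $(0,0,Y)$ comes from $H^0(K_\Pi,\mathbb F_2)$. Its Bockstein is the image of $(Y_\pi\psi_\pi)_\pi$, where $\psi_\pi$ is the character of the étale part modulo 4. This character is $\chi+f$ plus an unramified character. So (3) gives
$$\beta_1((0,0,Y),(0,0,Y'))=\sum_\pi t_\pi Y_\pi Y'_\pi.$$
By (G4), $(0,0,\mathbf1)\notin W_2^*$. Also, a nonzero $(0,0,Y)\in W_2$ must be supported where $t_\pi=0$. There are at most $2^{2N/3}$ such $Y$, all nonconstant, and each lies in $W_2$ with probability at most $2^{-N+O(|S|)}$. ∎

## 6. The higher digits

Fix $3\le k<m$. For the next lemma, fix $S$, the $B_z$, $\kappa$, and all but one of the large places, forming a set $\Pi'$. Take distinct $\pi_2,\dots,\pi_k\in\Pi'$ and nonzero $f_j\in V_{\pi_j}$. Put
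$$L=K(\wp^{-1}f_2,\dots,\wp^{-1}f_k).$$
This field has degree $2^{k-1}$ and genus $O(n)$.

Let $\pi_1\notin S\cup\Pi'$ split completely in $L$, and put $\Pi=\Pi'\cup\{\pi_1\}$. Call $\pi_1$ *exceptional* if there are $\tilde v=(g,\omega,Y)$ and $\tilde w=(g',\omega',Y')$ in $\mathcal H_B(L)$ such that:

- their residues above $\pi_1$ vanish;
- the right side of (6) vanishes for all $f\in V_{\pi_1}$ and all choices of $Z$;
- the following element of $(\Omega_{K^s}/\mathbb F_2\kappa)\otimes_{\mathbb F_2}H^1(L,\mathbb F_2)$ is nonzero:
$$\Theta=\sum_{\sigma\in\mathrm{Gal}(L/K)}\big(x(\sigma\tilde v)\otimes[\sigma g']+x(\sigma\tilde w)\otimes[\sigma g]\big).$$

**Lemma 8.** *There are $n^{O(1)}$ exceptional places.*

*Proof.* We construct a list of nonzero algebraic differentials, independent of $\pi_1$, whose zeros account for all exceptional places.

Since their residues vanish, $\tilde v$ and $\tilde w$ extend over $\pi_1$. Forgetting $Y,Y'$ there gives classes in the group $\mathcal H_B(L)$ formed with $\Pi'$. By (4), there are $n^{O(1)}$ such pairs.

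By Riemann–Roch, fix representatives with $g,g'$ regular outside $S$ and of polar degree $O(n)$. The operator $C$ lowers the order of any nonsimple pole. So the equation $(1+C)\omega=g\kappa$ shows that $\omega$ has polar degree $O(n)$, with at most simple poles above $\Pi'$. The same holds for $\omega'$.

Embed $K^s$ in $K_{\pi_1}^s$. The terms of (6) above $\pi_1$ equal $\int_{\pi_1}f\sum_\sigma\eta_\sigma$. Here $\eta_\sigma$ is formed from $\sigma\omega$, $\sigma\omega'$ and roots $Y_\sigma,Y'_\sigma\in K^s$ of $\wp Y_\sigma=\sigma g$ and $\wp Y'_\sigma=\sigma g'$. There are $O(1)$ choices of these roots.

At $z\in S$, define $Z$ using a fixed additive section of $\wp:\mathcal O_z\to\wp\mathcal O_z$ that preserves the powers of the maximal ideal. The remaining terms of (6) then give a linear functional of $f$ modulo a divisor of degree $O(n)$ supported on $S\cup\Pi'$.

This functional has $2^{|S|}$ extensions when each $\wp\mathcal O_z$ is enlarged to $\mathcal O_z$. If (6) vanishes on $V_{\pi_1}$, one of these extensions makes it vanish on all of $H^0(\mathcal O(\pi_1-\infty))$.

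On functions vanishing at $\infty$, each extension equals $\int_{S\cup\Pi'}f\xi$ for some $\xi\in\Omega_K$ of polar degree $O(n)$, regular outside $S\cup\Pi'$. To find $\xi$, prescribe its polar parts and adjust its residue at $\infty$. The residue theorem turns this expression into $\int_{\pi_1}f\xi$. By (SD), after changing $\xi$ by an element of the finite group $H^0(\Omega(\infty))$, the form
$$\Xi=\xi+\sum_\sigma\eta_\sigma$$
vanishes at a place above $\pi_1$.

We have obtained $n^{O(1)}$ forms $\Xi$. Each has polar degree $O(n)$ on a cover of bounded degree and genus $O(n)$, so each nonzero one has $O(n)$ zeros.

Finally, replacing $(Y,Y')$ by $(Y+e,Y'+e')$, with $e,e'\in\mathbb F_2$, changes $\eta$ by
$$e'(\omega+Y^2\kappa)+e(\omega'+Y'^2\kappa)+ee'\kappa.$$
Hence $\tau\Xi-\Xi\equiv\Theta(\tau)\pmod{\mathbb F_2\kappa}$ for $\tau\in\mathrm{Gal}(K^s/L)$. Since $\Theta\ne0$, we have $\Xi\ne0$. ∎

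Apply Lemma 8 and Markov's inequality with the conditioning used for (G2). A union bound over $(\log n)^{O(1)}$ tuples shows that with probability $1-o(1)$:

**(G5)** For $3\le k<m$, $\kappa\in\{0,\kappa_0\}$ and all distinct $\pi_1,\dots,\pi_k\in\Pi$, the place $\pi_1$ is exceptional for at most a fraction $q^{-d_0/2}$ of the tuples $(f_2,\dots,f_k)$.

Assume this from now on. Put
$$\theta(v,w)=x(v)\otimes y(w)+x(w)\otimes y(v),$$
and let $\mathbf e$ be the standard character of $\mathbb R/\mathbb Z$.

**Proposition 9.** *Let $3\le k<m$, $v\in W$ and $w\in W^*$. Suppose that $\theta(v,w)\ne0$ and that $\mathrm{res}(v),\mathrm{res}(w)$ have three common zeros. For every $\Phi\in\Lambda$ with $\Phi\equiv wMv\pmod2$,*
$$\big|\mathbb E_{f\in V}\,\mathbf e(\Phi(f)/2^{k+1})\big|\ll\exp(-c'\log^3n),$$
*where $c'>0$ is a constant.*

*Proof.* **Choice of places.** Choose a linear functional $\ell:\Omega_{K^s}/\mathbb F_2\kappa\to\mathbb F_2$ such that
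$$y_0=\ell(x(v))\,y(w)+\ell(x(w))\,y(v)\ne0\quad\text{in }\mathbb F_2^\Pi/\mathbf1.$$
Choose $\pi_2,\pi_3$ at which the coordinates of $y_0$ differ. Choose a common zero $\pi_1$ distinct from them, and further distinct places $\pi_4,\dots,\pi_k$. Put $V_1=V_{\pi_1}$. For $j\ge2$, let $V_j\subset V_{\pi_j}$ be the subgroup of elements split at $\pi_1$. It has index at most 2.

Let $\mathcal A\subset V_2\times\dots\times V_k$ be the set where $\Phi^{[k]}(\cdot,f_2,\dots,f_k)$ vanishes on $V_1$. Applying Cauchy–Schwarz $k$ times and using (5) gives
$$\big|\mathbb E\,\mathbf e(\Phi/2^{k+1})\big|^{2^k}\le\mathbb E_{f_j\in V_j}(-1)^{\Phi^{[k]}}=\Pr(\mathcal A).\tag7$$

**Auxiliary equations.** Let $\Lambda'$ be the $\mathbb F_2$-group ring of the dual of $V_2\oplus\dots\oplus V_k$. The decomposition group at $\pi_1$ acts trivially on it. Thus the residue at $\pi_1$ comes from a morphism
$$\mathcal C(\Lambda')\to R\Gamma(K_{\pi_1},\mu_2)\otimes\Lambda'\to\Lambda'[-1].$$
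Represent this morphism by a row vector $\rho$ over $\Lambda'$.

In Case $A_i$, let the column vector $\rho^*$ represent the class $(0,a\otimes1,0,0)\in H^2\mathcal C(\Lambda')$, where $a\in k(\pi_1)$ has trace 1. By (3), pairing with its translates gives the residues above $\pi_1$ of a dual class. In Case $+$ those residues are zero, and we put $\rho^*=0$.

A tuple $(f_2,\dots,f_k)$ defines a map
$$\Lambda'\to R=\mathbb F_2[\epsilon_2,\dots,\epsilon_k]/(\epsilon_j^2).$$
Let $\mathcal B$ be the set where the images of $M,\rho,\rho^*$ have no nonconstant terms. It is cut out by $O(\log^2n)$ equations, each multilinear in a nonempty subset of the variables.

Impose these equations on $\mathcal A$ one at a time. In any one variable, the fibres of the current set are subspaces or empty. So each equation retains at least half of the set, and
$$\Pr(\mathcal A)\le2^{O(\log^2n)}\Pr(\mathcal A\cap\mathcal B).\tag8$$

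**Tuples in $\mathcal A\cap\mathcal B$.** Take such a tuple with all $f_j\neq0$. We claim that $\pi_1$ is exceptional.

Here $R=\mathbb F_2[\mathrm{Gal}(L/K)]$, and $\mathcal C(R)$ is the mod 2 complex over $L$ by Shapiro's lemma. Its differential is zero. Let $\tilde v\in W(L)=R^s$ be the constant vector $v$. Let $\tilde w\in W^*(L)$ send $u\in R^{s^*}$ to the coefficient of $\epsilon_2\cdots\epsilon_k$ in $wu$.

The augmentation of $R$ induces the trace, and the inclusion of its socle induces restriction. These are adjoint under (3), so $\tilde v,\tilde w$ have traces $v,w$. Their residues above $\pi_1$ vanish, because $\rho,\rho^*$ are constant and $\pi_1$ is a common zero. Moreover,
$$\langle\delta_f\tilde v,\tilde w\rangle=\Phi^{[k]}(f,f_2,\dots,f_k)=0\qquad(f\in V_1).$$

Suppose that $\Theta=0$. Then
$$\tilde y=\sum_\sigma\big(\ell(x(\sigma\tilde v))\,y(\sigma\tilde w)+\ell(x(\sigma\tilde w))\,y(\sigma\tilde v)\big)\in\mathcal Y(L)$$
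has trivial Artin–Schreier class. It is therefore represented by $(0,Y)$ with all coordinates of $Y$ in $\mathbb F_2$. The trace of $Y$ vanishes at $\pi_2$ and $\pi_3$, where the local degrees are even. But the trace of $\tilde y$ is $y_0$, whose coordinates there differ. This contradiction proves the claim.

By (G5) and the lower bound on $|V_j|$, we get $\Pr(\mathcal A\cap\mathcal B)\ll q^{-d_0/2}$. Now use (7), (8) and $d_0=\log^3n$. ∎

In Case $+$, call $v\in W_k$ *active* if $v\ne0$. In Case $A_i$, call it active if $x(v)\ne0$, $y(v)\ne0$ and $\dim W_k\ge2$. Let $\nu_k(f)$ be the number of active vectors if $f$ is good, and zero otherwise.

**Proposition 10.** *For $4\le k\le m$, we have $\mathbb E\,\nu_k\le2^{5-k}+o(1)$.*

*Proof.* Let $3\le k<m$. For good $f$, orthogonality gives
$$\nu_{k+1}\le\sum_{v\in W_k\ \mathrm{active}}\frac1{|W_k^*|}\sum_{w\in W_k^*}(-1)^{\beta_k(v,w)}.$$
Partition the good $f$ by the value $M_0$ of $M(f)\bmod2^k$. For each $M_0,v,w$, fix lifts $a,b$ as in the definition of $\beta_k$.

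The indicator of $M(f)\equiv M_0$ is the average of $\mathbf e(\mathrm{tr}\,Q(M(f)-M_0)/2^k)$ over matrices $Q$. Apply Proposition 9 to $\Phi=bMa+2\,\mathrm{tr}(QM)$. There are $2^{O(\log^2n)}$ triples $(M_0,v,w)$, so the terms with $\theta(v,w)\ne0$ contribute $o(1)$ in total.

Put $e=1$ in Case $+$ and $e=2$ in Case $A_i$. For active $v$, at most $e$ vectors $w\in W_k^*$ have $\theta(v,w)=0$. In Case $+$ the equation forces $w=0$. In Case $A_i$ it forces $(x(w),y(w))$ to be zero or $(x(v),y(v))$, and goodness (b) applies.

Whenever $\nu_k>0$, we have $|W_k^*|\ge|W_k|\ge\max(\nu_k,2e)$. Hence
$$\mathbb E\,\nu_{k+1}\le\mathbb E\,\frac{e\,\nu_k}{|W_k^*|}+o(1)\le\min\big(2,\tfrac12\mathbb E\,\nu_k\big)+o(1).$$
Start with $k=3$ and iterate. ∎

## 7. Proof of the main results

*Proof of Theorem 1.* Choose $l\ge4$, put $I=l+c$ with $c$ as in Lemma 4, and choose $m\ge l$. Suppose that $f$ is good in every case, that $\chi+f$ has the same conductor as $\chi$, and that $r(\chi+f)\ge2$. We show that $\nu_m(f)>0$ in some Case $A_i$, or $\nu_l(f)>0$ in Case $+$.

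Let $H_i$ be the inverse limit of the groups $H^1\mathcal C$ for $E_i^{\chi+f}[2^t]$, as $t\to\infty$. Since $H^0\mathcal C(\mathbb F_2)=0$, the module $H_i$ is torsion-free and $H_i/2$ embeds in every $W_k$.

Its rank is at least 2. Indeed, at $\pi\in\Pi$ the étale part of a 2-adic Kummer class becomes unramified over the quadratic extension defined by $\chi+f$. The unramified $H^1$ there is finite, since the unit root of an ordinary elliptic curve is not 1. So a finite-index subgroup of the compact Selmer group has trivial étale parts at $\Pi$, and therefore lifts to $H_i$.

Take $v_0\in H_0\setminus2H_0$. By goodness (b), $x(\bar v_0)\ne0$. Suppose we have found $v_i\in H_i$, with $i<I$, such that $\mathrm{Ver}^iv_i=v_0$. Then $x(\bar v_i)\ne0$, because $x$ is restriction to $K^s$.

If $y(\bar v_i)\ne0$, then $\bar v_i$ is active at level $m$ in Case $A_i$, as required. Otherwise $\mathrm{Fr}\,v_i$ vanishes modulo 2, because Frobenius on 2-torsion factors through the étale quotient. Put $v_{i+1}=\frac12\mathrm{Fr}\,v_i$, so that $\mathrm{Ver}\,v_{i+1}=v_i$.

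Suppose this process reaches $v_I$. The image of $\mathrm{Ver}^I$ on $2^I$-torsion is the multiplicative part. So the global class of $v_0$ modulo $2^I$ comes from a multiplicative class $v^+$, which is nonzero modulo 2. By Lemma 4, the reduction of $v^+$ modulo $2^l$ satisfies the local conditions of Case $+$. Hence $\nu_l(f)>0$ in that case.

Lemma 7 and Proposition 10 now bound the upper density of $\{r\ge2\}$ by
$$2^{5-l}+(l+c)\,2^{5-m}.$$
Let $m\to\infty$, and then $l\to\infty$. ∎

*Proof of Corollary 2.* The rank is at most $r(\chi)$, which gives (1). By Theorem 1 and [TY], for 100% of twists $r(\chi)$ is 0 or 1 according as the root number is $+1$ or $-1$. When $r(\chi)=0$, [KT] gives the Birch–Swinnerton-Dyer conjecture and $L(E^\chi,1)\ne0$.

It remains to count signs. At a good place of $E$, the local root number of $E^\chi$ is $+1$, since $-1=1$ in $K$. So the global sign is determined by the components at $S_0$, whose limiting law was found in §2. At a pole of $j$, both split and nonsplit multiplicative twists occur. Both signs therefore have positive density, which completes (2).

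At a multiplicative place $z$, the two unramified twists have equal weight and opposite signs. This gives (3). The ramified twists have sign $+1$ and total probability $(|z|+1)^{-1}$, which is thus the mean local sign. Multiplying these means gives (4). ∎
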